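\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{proofof}[1]{\vspace{0.1in}\noindent{\sc Proof of #1.}}{\hfill\qed}

\newcommand{\E}{\mathbf{E}}
\newcommand{\OPT}{\mathbf{OPT}}
\newcommand{\SREV}{\mathbf{SRev}}
\newcommand{\Rev}{\mathbf{Rev}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\epsilon}
\newcommand{\auc}{\mathcal{A}}
\newcommand{\net}{\mathcal{N}}

\begin{document}
\title{Multi-Item Mechanism Design from Data:\\
First-Price Auctions Can Be Learned and Truthful Auctions Cannot}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An auctioneer who does not know her market can run an auction, study the bids, and use what she learns to choose the next auction. This loop would seem easiest to close with truthful auctions, whose bids are the participants' preferences. We show that with more than one item the opposite is true. For two additive bidders and two items, no finite number of past samples suffices to learn an auction that is Bayesian incentive compatible and nearly optimal. In advertising markets, a learned truthful auction can guarantee no more than the revenue of selling each kind of impression separately. This can fall short of the optimum by a logarithmic factor for independent values, and by an arbitrary factor for correlated ones. In contrast, every downward-closed multi-item environment has a family of first-price auctions that is closed under redesign. For independent values, polynomially many equilibrium bids from auctions in the family identify a new one whose revenue, in \emph{every} Bayes-Nash equilibrium, is within $\eps$ of that of the optimal multi-dimensional mechanism. The guarantee continues to hold when the market drifts.
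\end{abstract}

\section{Introduction}

\citet{CHN14} posed the problem of an auctioneer in a slowly changing market who must keep her auction tuned using only the bids that it generates. Such an auction has two jobs: it must earn revenue now, and it must produce the data from which its successor will be designed. They studied the problem for identically distributed single-dimensional bidders and obtained a constant approximation to the optimal revenue. They treated first-price and all-pay formats as a constraint imposed by practice, since a truthful auction would make inference trivial. This paper solves the problem for multi-dimensional bidders, with the optimal mechanism as the benchmark. In this setting non-truthful formats turn out to be necessary.

As an example, consider a publisher who sells the next visit to her site. The visitor is of one of two kinds, with probabilities $q_1$ and $q_2$, and an advertiser values the two kinds at $t_1$ and $t_2$. It often pays to bundle: for a flat fee $p$, the ad is shown to whoever comes. The advertiser accepts if $q_1t_1+q_2t_2\ge p$. A truthful version of this offer must make the decision on his behalf, and so it must know $q_1/q_2$ exactly. With an estimate, the boundary between accepting and declining is slightly tilted, and the types near it prefer to lie. One might expect that this defect can be repaired at a small cost in revenue. We show that the only repair is to give up bundling altogether. The same obstacle arises with a fixed supply, where a competitor's demand plays the role of the visitor.

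With one advertiser the remedy is to let him decide for himself. With several, each bidder's decision changes what the others can receive. A small forecasting error changes some decisions, these changes enlarge the error, and the equilibrium may end up far from the intended outcome. Our second task is to design an auction in which this cannot happen.

\paragraph{Model and Justification}

There are $n$ agents with independent types and $m$ items. Values are additive and the feasibility constraint is an arbitrary downward-closed one. Additive bidders, unit-demand bidders and position environments are special cases. The supply may be random and realized after the bids are placed, as it is in advertising.

We require the auction to be fixed by \emph{past} data. Once it is announced, it sees one profile of bids and nothing else. This is the usual model in the study of sample complexity, and the natural one for an auctioneer who runs one auction at a time.

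We require \emph{exact} equilibrium, and in our positive results we consider the worst one. An approximately truthful auction comes with no guarantee about what optimizing bidders will do in it, and hence none about its revenue or its data.

\paragraph{Results and organization}

\begin{itemize}
\item In Section~\ref{s:ads} we determine the revenue that truthful auctions can guarantee in advertising markets when they are learned from data. Whatever the number of samples, it is the revenue of selling separately (Theorem~\ref{t:ads}). The optimum can be larger by a factor $(1-o(1))\ln m$ for independent values, and by any factor for two correlated values.

\item In Section~\ref{s:two} we show that the sample complexity of truthful revenue maximization is infinite in the standard model, with fixed supply, two additive bidders and two independent items (Theorem~\ref{t:two}). Even an auction that may draw fresh hidden samples each time it is run needs $\Omega(1/\eps)$ of them to come within $\eps$ of the optimum, however much past data it has.

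\item In Section~\ref{s:logit} we show that optimal mechanisms are approximated by mechanisms that respond smoothly to the reports.

\item In Section~\ref{s:fp} we use these to construct a first-price auction from any estimate of the market. Each agent submits $O(n^2m/\eps)$ vectors of item prices and pays his own price for what he wins. In every equilibrium the bids reveal the types. If the estimate has inverse-polynomial accuracy, every equilibrium has revenue within $\eps$ of optimal (Theorem~\ref{t:fp}).

\item It follows that, for independent values, an auctioneer who redesigns from the last $\mathrm{poly}(n,m,1/\eps)$ rounds of her own bids stays within $\eps$ of the optimal revenue, even if the market drifts at an inverse-polynomial rate (Theorem~\ref{t:loop}). With random supply the polynomial also depends on the number of supply states.
\end{itemize}

\paragraph{Related Work}

The program of \citet{CHN14} is developed further by \citet{CHNS}. \citet{HT19} extend it to asymmetric single-dimensional agents and obtain nearly optimal revenue for regular distributions. Their mechanisms need hidden samples from their own bid distribution at run time. The dashboards of \citet{HJNZ19} invert bids against a published forecast, as we do, for long-lived single-dimensional agents. For multi-item revenue, \citet{DFLSV} obtain constant approximations from non-truthful auctions with entry fees.

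\citet{GW21} learn nearly optimal multi-item auctions from polynomially many samples of \emph{values}, and \citet{BCD20} extend this to structured correlation. With several bidders and items, these auctions are only approximately truthful. Brustle et al.\ remark that this is unavoidable in their setting. Gonczarowski and Weinberg ask, as their main open problem, whether polynomially many samples suffice to make such an auction exactly truthful. Theorem~\ref{t:two} shows that no number of samples suffices if they are drawn before the auction is fixed. For samples drawn at run time, as in \citet{DHKN17} and \citet{COVZ21}, we give only a lower bound.

Gaps between truthful and non-truthful mechanisms were introduced by \citet{FH18}; see also \citet{FHL21} and the survey of \citet{H26}. Those gaps concern a designer who knows very little about the prior. Ours persist when her uncertainty is arbitrarily small. Our proofs start from an observation that \citet{JMM12} made for interdependent values: incentive compatibility for a range of beliefs turns interim first-order conditions into ex post ones. We bound the revenue of the mechanisms that meet these conditions. They need not be dominant-strategy mechanisms, so the known gap between Bayesian and dominant-strategy revenue \citep{Y17} does not give our results.

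The smoothing in Section~\ref{s:logit} adapts known tools. These are surrogate matching \citep{HKM11}, its version with discounted prices \citep{DW12,RW15}, entropy regularization \citep{DHKN17,COVZ21}, and the payments of the exponential mechanism \citep{HK12}. The idea of eliciting types with small stakes and then unraveling a sequence of small slices of the outcome is due to \citet{AM92}. They fine the first deviator. A first-price auction cannot levy fines, and we use spare capacity instead. Finally, a seller can dispense with data by asking agents to report a commonly known prior \citep{CR05}. Our auctions do not need the agents to know the market any better than the seller does.

\section{Preliminaries}\label{s:prelim}

\subsection{Auction Theory}

Agent $i$ has a private type $t_i\in[0,1]^m$ and utility $t_i\cdot x_i-p_i$. Here $x_{ij}$ is the probability that he receives item $j$, and $p_i$ is his expected payment. After the bids are placed, the auctioneer observes a \emph{state} $\sigma$ from a finite set $\Sigma$. She must then choose an allocation in $X_\sigma\subseteq[0,1]^{nm}$, a known set that is nonempty, closed, convex and downward closed. A \emph{market} $F=(F_0,F_1,\dots,F_n)$ gives the distribution $F_0$ of the state and the distribution $F_i$ of each type. These are independent of one another. The market has \emph{independent items} if $F_1,\dots,F_n$ are product distributions.

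\paragraph{Truthful mechanisms}
A direct mechanism maps reported types and the state to a feasible allocation and payments. In a market $F$ it induces interim rules $z_i(r)\in[0,1]^m$ and $p_i(r)$ for agent $i$ with report $r$. It is \emph{truthful for $F$} if each agent has a set $S_i$ of types, of probability one, such that
\[
t\cdot z_i(t)-p_i(t)\ \ge\ \max\{0,\ t\cdot z_i(r)-p_i(r)\}\qquad\text{for all }t,r\in S_i.
\]
This is the weakest form of Bayesian incentive compatibility and individual rationality, which only strengthens our results. It implies that $p_i$ is at most $m$ and is bounded below on $S_i$. Write $\Rev(M,F)$ for the expected revenue of $M$, and $\OPT(F)\le nm$ for its supremum over truthful mechanisms. By the revelation principle, $\OPT(F)$ also bounds the equilibrium revenue of every non-truthful mechanism with voluntary participation.

For a truthful mechanism define
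\begin{equation}\label{eq:u}
u_i(t)=\max\Big\{0,\ \sup_{r\in S_i}\big(t\cdot z_i(r)-p_i(r)\big)\Big\}.
\end{equation}
This function is nonnegative, convex, and $1$-Lipschitz in the $\ell_1$ norm. At $t\in S_i$ it equals the agent's utility, and $z_i(t)$ is a subgradient. Convex functions are differentiable almost everywhere, which gives the following standard fact \citep{R87}.

\begin{lemma}\label{l:grad}
If $F_i$ has a positive density on a box, then $z_i=\nabla u_i$ and $p_i(t)=t\cdot\nabla u_i(t)-u_i(t)$ almost everywhere on the box.
\end{lemma}

\paragraph{First-price auctions}
Our first-price auctions divide the supply into \emph{buckets}. Agent $i$ submits a vector $b_i^k$ of item prices for each bucket $k$, chosen from a published set. The auction assigns him quantities $x_i^k$, and the totals $x_i=\sum_kx_i^k$ must be feasible. He pays $\sum_k b_i^k\cdot x_i^k$ and nothing else. When items are indivisible, an item that he wins is attributed to a random bucket in proportion to these quantities. Bayes-Nash equilibria (BNE) may be mixed.

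\subsection{Statistical Model and Methods}

A \emph{sample} consists of a state and a profile of types. It is what one run of a truthful mechanism reveals. A \emph{learner} receives $N$ independent samples, may toss coins, and outputs a mechanism. All maps and events are taken to be measurable. Our impossibility results use the following principle.

\begin{lemma}\label{l:count}
Let $\{F^\tau\}$ be a family of markets whose sample distributions are mutually absolutely continuous. For each $\tau$, call some set of mechanisms good for $\tau$. Suppose that no mechanism is good for more than $T$ values of $\tau$. Then for every learner, all but countably many $\tau$ have this property: for every $N$, the output on $N$ samples from $F^\tau$ is good for $\tau$ with probability zero.
\end{lemma}
\begin{proof}
Fix $N$ and a reference market $F^{\tau_0}$. Let $E_\tau$ be the set of samples and coins on which the output is good for $\tau$. No point lies in more than $T$ of these sets, so every finite sum of the probabilities $\Pr_{\tau_0}[E_\tau]$ is at most $T$. Hence only countably many of them are positive. By absolute continuity, $\Pr_\tau[E_\tau]=0$ for all other $\tau$. Take the union of the exceptional sets over $N$.
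\end{proof}

Let $\TV$ denote total variation distance and $W$ the Wasserstein distance for the $\ell_1$ norm. We measure estimation error by
\[
d(F,G)=nm\,\TV(F_0,G_0)+\sum_{i=1}^n W(F_i,G_i).
\]
The next bound is routine (see the appendix for a proof).

\begin{lemma}\label{l:est}
Draw one sample from each of $N$ markets, independently, where each market is within distance $\Delta$ of $F$. Let $G_0$ be the empirical distribution of the state.
\begin{itemize}
\item[(i)] Suppose that all these markets and $F$ have independent items, and let $G_i$ be the product of agent $i$'s empirical marginals. With probability at least $1-\zeta$,
\[
d(F,G)\le\Delta+nm\big(\sqrt{|\Sigma|}+\sqrt{2\ln(1/\zeta)}\big)/\sqrt N .
\]
\item[(ii)] In general, let $G_i$ be the empirical distribution of $t_i$. For any integer $H\ge1$ the same bound holds with the extra term $nm\big(1/H+\sqrt{H^m/N}\big)$.
\end{itemize}
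\end{lemma}

\section{Limits of truthful auctions}\label{s:neg}

A learner cannot tell nearby markets apart, so the mechanism that it outputs must be truthful for several of them at once. In this section we show that this requirement is costly.

\subsection{Advertising markets}\label{s:ads}

In an \emph{advertising market} the state is the kind of impression, $\Sigma=\{1,\dots,m\}$. In state $j$ there is one unit of item $j$ and none of any other item. Write $q_j$ for the probability of state $j$. For known $q$ this is the same as selling one unit of each of $m$ items to additive agents with values $q_jt_{ij}$ \citep[cf.][]{DPT16}.

Let $\mathbf{Mye}_j$ be the optimal revenue from a single item when the agents' values are distributed as $t_{1j},\dots,t_{nj}$ \citep{M81}. The revenue of \emph{selling separately} is $\SREV(F)=\sum_jq_j\mathbf{Mye}_j$. It is earned by a mechanism that is truthful for every $q$, and which can be learned up to any $\eps$ \citep{GHZ19}. Nothing better is possible.

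\begin{lemma}\label{l:sep}
Let $F_1,\dots,F_n$ have positive densities on $(0,1)^m$. Let $q$ and $q'$ have full support and satisfy $q_k/q_j\ne q'_k/q'_j$ for all $j\ne k$. A mechanism that is truthful for both $q$ and $q'$ earns at most $\SREV$ in each of the two markets.
\end{lemma}
\begin{proof}
Fix an agent $i$. Let $g_j(t)$ be the probability that he wins the impression when he reports $t$ and the state is $j$. It does not depend on the distribution of the state. Let $u$ and $u'$ be his utility functions \eqref{eq:u} in the two markets. By Lemma~\ref{l:grad}, $\partial_ju=q_jg_j$ and $\partial_ju'=q'_jg_j$ almost everywhere.

The Lipschitz function $f=u/q_j-u'/q'_j$ has $\partial_jf=0$, so it does not depend on $t_j$. For $k\ne j$, its derivative $\partial_kf=(q_k/q_j-q'_k/q'_j)\,g_k$ is a nonzero multiple of $g_k$. So, up to a null set, $g_k$ does not depend on $t_j$. This holds for every $j\neq k$, and therefore $g_k(t)=h_k(t_k)$ almost everywhere for some function $h_k$. It follows that
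\[
u(t)=u(0)+\sum_jq_j\int_0^{t_j}h_j .
\]
Since $u$ is convex, each $h_j$ can be taken nondecreasing. Since $u(0)\ge0$, the agent's interim payment is at most $\sum_jq_j\big(t_jh_j(t_j)-\int_0^{t_j}h_j\big)$.

Now fix $j$ and define a single-item auction. It collects the values $t_{1j},\dots,t_{nj}$, draws each agent's other coordinates from their conditional distribution, and allocates as the given mechanism does in state $j$. Agent $i$'s interim allocation is the monotone function $h_j$. Charging him $t_jh_j(t_j)-\int_0^{t_j}h_j$ makes the auction truthful. These charges, summed over agents, therefore have expectation at most $\mathbf{Mye}_j$. Multiply by $q_j$ and sum over $j$. The argument for $q'$ is the same.
\end{proof}

\begin{theorem}\label{t:ads}
Let $F_1,\dots,F_n$ have positive densities on $(0,1)^m$ and let $q$ have full support. For real $\tau$, let $F^\tau$ be the advertising market in which state $j$ has probability proportional to $q_je^{j\tau}$. For every learner, all but countably many $\tau$, and every $N$, the following holds with probability one. The mechanism learned from $N$ samples either is not truthful for $F^\tau$ or earns at most $\SREV(F^\tau)$.
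\end{theorem}
\begin{proof}
Call a mechanism good for $\tau$ if it is truthful for $F^\tau$ and earns more than $\SREV(F^\tau)$. By Lemma~\ref{l:sep}, no mechanism is good for two values of $\tau$. Apply Lemma~\ref{l:count}.
\end{proof}

The learner may know the type distributions exactly, and may know $\tau$ to within any positive tolerance. The known gaps between selling separately and selling optimally \citep{HN17,HN19} now become gaps between truthful and non-truthful mechanisms.

\begin{corollary}\label{c:gap}
For every learner there are advertising markets of each of the following kinds in which, for every $N$ and with probability one, its output either is not truthful or earns at most $\gamma\,\OPT$:
\begin{itemize}
\item[(i)] markets with $m$ independent items, for $\gamma=(1+o(1))/\ln m$;
\item[(ii)] markets with two correlated items, for any given $\gamma>0$.
\end{itemize}
\end{corollary}
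\begin{proof}
Take one agent. By Theorem~\ref{t:ads} it suffices to give a positive density for which $\SREV\le\gamma\,\OPT$ for all $q$ near the uniform distribution.

For (i), let the values be independent with $\Pr[t_j\ge v]=(1-v)/(1+mv)$. No price earns more than $1/m$, so $\SREV\le1/m$. Integration gives $\E[t_j]\ge(\ln m-1)/m$ and $\E[t_j^2]\le1/m$. If every $q_j\le2/m$, the value $\sum_jq_jt_j$ of being served in every state has variance at most $2/m^2$. By Chebyshev's inequality, a flat fee of $(\ln m-1-\sqrt{\ln m})/m$ is accepted with probability at least $1-2/\ln m$.

For (ii), \citet{HN19} show that there are distributions on $[0,1]^2$ for which the ratio of the optimal revenue to that of selling separately is arbitrarily large. For additive agents with bounded values, optimal revenue is continuous in the Prokhorov distance \citep{BCD20}. This applies to $\OPT$ and to each term of $\SREV$. So the ratio stays large when the distribution is perturbed to have a positive density and $q$ is near $(1/2,1/2)$.
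\end{proof}

The order in (i) is tight, because selling separately is an $O(\log m)$ approximation for independent items \citep{BILW20}.

\subsection{Two bidders and two items}\label{s:two}

We now remove the random supply. There is one unit of each of two items, and there are two additive agents. This is the smallest possible case: with one agent or one item, nearly optimal truthful auctions can be learned \citep{GW21}.

We also give the mechanism more power. Each time it is run, it may draw $T-1$ \emph{run-time samples} from the market. The agents do not see them, and the interim rules average over them. The case $T=1$ is the model of Section~\ref{s:prelim}.

Let $c=1/(12T)$, and for $q\in[c,1.01c]$ define a market $F^q$ with independent items. Agent 1's type is uniform on $[0,1]\times[0,c]$. Agent 2's type is $(0,0)$, or \emph{low}, with probability $q$, and is $(1,0)$, or \emph{high}, otherwise.

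Consider the following mechanism. Agent 2 buys item 1 at price $1$ if he is high. Agent 1 is offered item 2, together with item 1 if it is unsold, for a flat fee of $c\sqrt{2/3}$. His value for this package is $qt_1+t_2\ge c\,(t_1+t_2/c)$. The variables $t_1$ and $t_2/c$ are independent and uniform on $[0,1]$, so he accepts with probability at least $2/3$. Hence
\begin{equation}\label{eq:lower}
\OPT(F^q)\ \ge\ 1-q+0.544\,c .
\end{equation}

\begin{lemma}\label{l:two}
Suppose that a mechanism with $T-1$ run-time samples is truthful for $F^q$ at $T+1$ distinct values of $q\in[c,1.01c]$. Then at each of these values its revenue is at most $1-q+0.524\,c$.
\end{lemma}
\begin{proof}
Let $k$ be the number of low types of agent 2 among his report and the $T-1$ samples. It has probability $w_k(q)=\binom Tkq^k(1-q)^{T-k}$. Given $k$, the distribution of agent 2's report and the samples does not depend on $q$, and agent 2 is low with probability $k/T$. Given $k$ and agent 1's report $t$, let $x^k(t)\in[0,1]^2$ be agent 1's allocation. Let $\xi^k(t)$ be the conditional probability that agent 2 is high and agent 1 gets item 1. Neither depends on $q$, and
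\begin{equation}\label{eq:xi}
x_1^k\le k/T+\xi^k .
\end{equation}

By Lemma~\ref{l:grad}, at each of the $T+1$ values of $q$, agent 1's utility function satisfies $\nabla u_q=\sum_kw_k(q)x^k$ almost everywhere. The polynomials $w_0,\dots,w_T$ form a basis for those of degree at most $T$, so the matrix $(w_k(q))$ is invertible. Inverting it gives Lipschitz functions $u^0,\dots,u^T$ with
\[
u_q=\sum_kw_k(q)\,u^k\qquad\text{and}\qquad\nabla u^k=x^k\ \text{ almost everywhere.}
\]
These functions need not be convex, but they are nondecreasing in each coordinate. Agent 1's expected payment is $\sum_kw_k(q)R_k$, where $R_k=\E[t\cdot\nabla u^k-u^k]$.

If $v$ is uniform on $[0,b]$ and $g$ is Lipschitz, integration by parts gives
\[
\E[vg'(v)-g(v)]=\E[(2v-b)g'(v)]-g(0).
\]
Also $\E[(2v-b)^+]=b/4$. For $k=0$ we apply the identity to the second coordinate, and for $k\ge1$ to the first. With \eqref{eq:xi} this gives
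\begin{align*}
R_0&\le c/4-u^0(0)+\E[t_1x_1^0]\ \le\ c/4+\E[\xi^0]-u^0(0),\\
R_k&\le\E[(2t_1-1)^+x_1^k]-u^k(0)+\E[t_2]\ \le\ \tfrac{k}{4T}+c/2+\E[\xi^k]-u^k(0).
\end{align*}
Let $\xi=\sum_kw_k(q)\E[\xi^k]$. We have $u_q(0)\ge0$, $\E[k]=Tq$ and $\Pr[k\ge1]\le Tq$. So agent 1 pays at most $(q+c+cTq)/4+\xi$. Agent 2 pays at most his expected value for what he receives, which is at most $1-q-\xi$. Finally, $(q+c+cTq)/4\le c\,(1.01+1+1.01/12)/4<0.524\,c$.
\end{proof}

Call a mechanism good for $q$ if it is truthful for $F^q$ and earns more than $1-q+0.524\,c$. By Lemma~\ref{l:two}, no mechanism is good for more than $T$ values of $q$. Lemma~\ref{l:count} and inequality \eqref{eq:lower} give the following theorem, since $0.02\,c=1/(600T)$.

\begin{theorem}\label{t:two}
Let $T\ge1$, and consider any learner that outputs mechanisms with $T-1$ run-time samples. For all but countably many $q\in[c,1.01c]$ and every $N$, the following holds with probability one. The mechanism learned from $N$ samples either is not truthful for $F^q$ or earns at most $\OPT(F^q)-1/(600T)$.
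\end{theorem}

Suppose that the mechanism behind \eqref{eq:lower} decides for agent 1 as if $q$ were $c$. It is then $(q-c)$-approximately incentive compatible for $F^q$, and it still earns $1-q+0.544\,c$. Take $T=1$ and $q$ close to $c$. The proof shows that making this mechanism exactly truthful from past samples costs $1/600$ in revenue, however small its incentive error is.

\section{Logit mechanisms}\label{s:logit}

We turn to the positive result. An optimal mechanism can change its allocation abruptly when a report changes slightly. Our first step is to replace it with a mechanism in which a nearly optimal report has nearly the same effect as the true one.

\begin{definition}
A \emph{logit mechanism} with precision $\lambda\ge1$ gives each agent $i$ a set of options $A_i$, a probability measure $\nu_i$ on $A_i$, and a \emph{forecast} $\pi_i:A_i\to[0,1]^m$ with $\nu_i(\pi_i=0)>0$. It also has an allocation rule $x(a,\sigma)\in X_\sigma$ on profiles of options. For a report $r\in[0,1]^m$ define
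\begin{align*}
U_i(r)&=\tfrac1\lambda\ln\int e^{\lambda r\cdot\pi_i}\,d\nu_i, &
d\mu_{i,r}&=e^{\lambda(r\cdot\pi_i-U_i(r))}\,d\nu_i,\\
z_i(r)&=\int\pi_i\,d\mu_{i,r}=\nabla U_i(r), &
P_i(r)&=r\cdot z_i(r)-U_i(r).
\end{align*}
The mechanism draws options $a_i\sim\mu_{i,r_i}$ independently, allocates $x(a,\sigma)$, and charges $P_i(r_i)$. Write $y(r,\sigma)\in X_\sigma$ for its expected allocation on the report profile $r$.

The mechanism is \emph{calibrated} to a market $G$ if $\pi_i(a_i)$ is always the expectation of $x_i(a_i,a_{-i},\sigma)$ when the state and the other reports are drawn from $G$. In that case $z_i$ is agent $i$'s interim allocation rule in $G$.
\end{definition}

We drop the index $i$ when the agent is fixed. Define
\[
D(t,r)=U(t)-\big(t\cdot z(r)-P(r)\big),\qquad h(t,r)=\TV(\mu_t,\mu_r).
\]
Thus $D(t,r)$ is the utility that type $t$ loses by reporting $r$, according to the forecast.

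\begin{lemma}\label{l:logit}
For all $t,r\in[0,1]^m$:
\begin{itemize}
\item[(i)] $P(r)=\KL(\mu_r\|\nu)/\lambda$, $\ D(t,r)=\KL(\mu_r\|\mu_t)/\lambda$, and $0\le P(r)\le r\cdot z(r)$;
\item[(ii)] $h(t,r)\le\sqrt{\lambda D(t,r)/2}$, $\ D(t,r)\le\|t-r\|_1$, and $h(t,r)\le\lambda\|t-r\|_1$;
\item[(iii)] $|P(t)-P(r)|\le m\,h(t,r)$.
\end{itemize}
In particular, a logit mechanism calibrated to $G$ is truthful for $G$.
\end{lemma}
\begin{proof}
The identities in (i) follow by substituting the densities, and the upper bound on $P$ holds because $U\ge0$. Truthfulness follows from $D\ge0$ and $U\ge0$.

The first bound in (ii) is Pinsker's inequality. Since $\|z(t)-z(r)\|_\infty\le h(t,r)$, we have
\[
\tfrac4\lambda\,h(t,r)^2\le D(t,r)+D(r,t)=(t-r)\cdot(z(t)-z(r))\le\|t-r\|_1\,h(t,r),
\]
which gives the other two. For (iii), note that
\[
P(r)=t\cdot z(r)-U(t)+D(t,r)\ge t\cdot z(t)-m\,h(t,r)-U(t)=P(t)-m\,h(t,r),
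\]
and exchange $t$ and $r$.
\end{proof}

Logit mechanisms of polynomial precision are nearly optimal. It is essential that the precision does not depend on the size of the support of the market (see the appendix for a proof).

\begin{theorem}\label{t:smooth}
Let $\theta\in(0,1)$, and let $\lambda$ be a positive integer with $(3+\ln\lambda)/\lambda\le\theta^2$. Let $M$ be truthful for a market $F$, and let $G$ be a market with finite support. There is a logit mechanism with precision $\lambda$, calibrated to $G$, whose revenue in $G$ is at least
\[
\Rev(M,F)-2nm\theta-2\,d(F,G)/\theta .
\]
\end{theorem}

Let $L(G)$ be the logit mechanism obtained by applying the theorem with $F=G$ to an optimal mechanism for $G$. It depends on $G$ alone, and it earns at least $\OPT(G)-2nm\theta$ in $G$. Logit mechanisms calibrated to $G$ are truthful for $G$, so the theorem also bounds $\OPT(G)$ from below in terms of $\OPT(F)$. Together these give, for every market $F$,
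\begin{equation}\label{eq:LG}
\Rev(L(G),G)\ \ge\ \OPT(F)-4nm\theta-2\,d(F,G)/\theta .
\end{equation}

\section{Inference and redesign in first-price auctions}\label{s:fp}

Fix $\eps\in(0,1)$ and set
\[
\theta=\frac{\eps}{10nm},\quad\kappa=\frac\theta n,\quad K=\Big\lceil\frac n\theta\Big\rceil,\quad\beta=\frac1{1+3\theta},\quad\delta=\frac{2\kappa^2}\lambda,\quad\omega=\frac{\delta}{4m\lambda}.
\]
Here $\lambda=O(\theta^{-2}\log(1/\theta))$ is the least integer allowed in Theorem~\ref{t:smooth}. Thus $1/\omega=\tilde O(n^8m^7/\eps^6)$. Fix an estimate $G$ with finite support. In this section $U_i$, $z_i$, $P_i$, $D_i$, $h_i$ and $y$ refer to $L(G)$.

\subsection{The auction}

We first express the payments of $L(G)$ as item prices. Define
\[
B_i(r)=\frac{P_i(r)}{r\cdot z_i(r)}\;r ,
\]
with $B_i(r)=r/2$ if the denominator is zero. By Lemma~\ref{l:logit}, $0\le B_i(r)\le r$ and $B_i(r)\cdot z_i(r)=P_i(r)$. So $B_i(r)$ is the shaded bid of type $r$. It determines $r$.

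\begin{lemma}
The map $B_i$ is injective.
\end{lemma}
\begin{proof}
The map sends each ray $\{sv:s\ge0\}$ into itself. It suffices to show that it is strictly increasing along each ray. If $v\cdot\pi_i=0$ almost surely under $\nu_i$, then $B_i(sv)=sv/2$. Otherwise $v\cdot\pi_i$ is not constant, because $\nu_i(\pi_i=0)>0$. The function $f(s)=U_i(sv)$ then has $f(0)=0$, $f'>0$ and $f''>0$. We have $B_i(sv)=(s-f(s)/f'(s))\,v$, and the derivative of the coefficient is $ff''/f'^2$, which is positive for $s>0$.
\end{proof}

Let $\net\subset[0,1]^m$ be a finite set that contains $0$ and has a point within $\ell_1$ distance $\delta/2$ of every type. Let $\bar x_{ij}(\sigma)=\max\{x_{ij}:x\in X_\sigma\}$.

\begin{definition}
The first-price auction $\auc(G)$ has buckets $0,1,\dots,K$ and runs as follows.
\begin{enumerate}
\item Agent $i$ submits $b_i^0\in[0,1/2]^m$ and $b_i^1,\dots,b_i^K\in B_i(\net)$. Let $\ell_i=2b_i^0$, and let $r_i^k=B_i^{-1}(b_i^k)$ for $k\ge1$.
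\item Call the bid $b_i^k$, for $k\ge1$, \emph{consistent} if $D_i(\ell_i,r_i^k)\le\delta$. Let $k_i$ be the first bucket in which some agent \emph{other than} $i$ has an inconsistent bid, or $\infty$ if there is none.
\item In state $\sigma$, agent $i$ receives
\[
x_{ij}^0=\frac{\beta\theta}{nm}\,\bar x_{ij}(\sigma)\,\ell_{ij},\qquad
x_i^k=\frac\beta K\,\mathbf 1[k\le k_i]\;y_i(r_i^k,\ell_{-i},\sigma)\quad(k\ge1),
\]
and pays $\sum_kb_i^k\cdot x_i^k$.
\end{enumerate}
\end{definition}

Bucket $0$ is a small experiment in which an agent's allocation is proportional to his bid. In each other bucket, an agent plays $L(G)$ against the types that his opponents revealed in the experiment, and not against their bids in that bucket. This prevents errors from feeding back. It also means that the agents' allocations are computed from different profiles, so we must check that they fit together.

\begin{lemma}\label{l:feasible}
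The allocation of $\auc(G)$ is feasible for all bids and all states.
\end{lemma}
\begin{proof}
Fix $\sigma$, and for $x\ge0$ let $|x|=\inf\{s>0:x\in sX_\sigma\}$. This function is monotone, subadditive and positively homogeneous, and $|x|\le1$ exactly when $x\in X_\sigma$. We identify an allocation to one agent with the profile that gives nothing to the others. By downward closure and convexity, $|x^0|\le\beta\theta$. For $k\ge1$ write $x^k=(\beta/K)\,Y^k$. Let $k^*$ be the first bucket that contains an inconsistent bid, or $\infty$ if there is none.

Suppose that $k<k^*$. By Lemma~\ref{l:logit}(ii), $h_i(\ell_i,r_i^k)\le\kappa$ for all $i$. We have $Y_i^k\le y_i(\ell,\sigma)+e_i$, where
\[
e_i=\int x_i(a,\sigma)\,\big(\mu_{i,r_i^k}-\mu_{i,\ell_i}\big)^+(da_i)\prod_{j\ne i}\mu_{j,\ell_j}(da_j).
\]
This is an integral of feasible allocations against a measure of mass at most $\kappa$, so $|e_i|\le\kappa$. Therefore $|Y^k|\le1+n\kappa=1+\theta$.

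If $k=k^*$, then $|Y^k|\le n$, since each agent's part is feasible on its own. If $k>k^*$, let $j$ be an agent who is inconsistent in bucket $k^*$. Every other agent $i$ has $k_i=k^*$ and receives nothing, so $|Y^k|\le1$.

Summing over buckets, $\big|\sum_kx^k\big|\le\beta\,(\theta+1+\theta+n/K)\le1$.
\end{proof}

\subsection{Inference and revenue in equilibrium}

From now on we consider markets in which every agent can get every item with positive probability, that is, $\E[\bar x_{ij}(\sigma)]>0$ for all $i$ and $j$. Participation is voluntary, since an agent can bid zero and pay nothing.

\begin{theorem}\label{t:fp}
For every market $F$ and every estimate $G$ with finite support:
\begin{itemize}
\item[(i)] $\auc(G)$ has a pure BNE, and in every BNE $b_i^0=t_i/2$ almost surely;
\item[(ii)] if $d(F,G)\le\omega$, every BNE of $\auc(G)$ has revenue at least $\OPT(F)-\eps$.
\end{itemize}
\end{theorem}
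\begin{proof}
The index $k_i$ does not depend on agent $i$'s bids. So his utility is a sum of $K+1$ terms, and term $k$ involves none of his bids except $b_i^k$. A best response maximizes each term separately. Moreover, term $k$ depends on the other agents only through their bids in buckets $0,\dots,k-1$.

Term $0$ has expectation $\frac{\beta\theta}{nm}\sum_j\E[\bar x_{ij}]\,\ell_{ij}(t_{ij}-\ell_{ij}/2)$, which is uniquely maximized at $\ell_i=t_i$. We obtain a pure BNE by choosing the strategies one bucket at a time, each as the first best response in a finite set to the strategies in earlier buckets. This proves (i).

For (ii), let $z_i^F(r)=\E_F[y_i(r,t_{-i},\sigma)]$ be the true interim allocation. By calibration, $z_i(r)$ is the same expectation under $G$. Couple the two markets optimally and use $h_j(t,t')\le\lambda\|t-t'\|_1$. This gives $\|z_i^F(r)-z_i(r)\|_\infty\le\lambda\,d(F,G)$, and hence
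\begin{equation}\label{eq:forecast}
\big|v\cdot(z_i^F(r)-z_i(r))\big|\le m\lambda\omega=\delta/4\qquad\text{for all }v\in[-1,1]^m .
\end{equation}

Fix a BNE. We show by induction on $k\ge1$ that all bids in bucket $k$ are almost surely consistent. Suppose that this holds for the earlier buckets. Then $k\le k_i$ almost surely, and $\ell=t$ by (i). So agent $i$ with type $t_i$ chooses $r_i^k\in\net$ to maximize $(t_i-B_i(r))\cdot z_i^F(r)$. By \eqref{eq:forecast}, this objective is within $\delta/4$ of
\[
(t_i-B_i(r))\cdot z_i(r)=U_i(t_i)-D_i(t_i,r).
\]
By Lemma~\ref{l:logit}(ii), some $r\in\net$ has $D_i(t_i,r)\le\delta/2$. Every maximizer therefore has $D_i(t_i,r_i^k)\le\delta$, which completes the induction.

Consistency gives $h_i(t_i,r_i^k)\le\kappa$. By \eqref{eq:forecast} and Lemma~\ref{l:logit}(iii), agent $i$'s interim payment in bucket $k$ is $\beta/K$ times
\[
B_i(r_i^k)\cdot z_i^F(r_i^k)\ \ge\ P_i(r_i^k)-\delta/4\ \ge\ P_i(t_i)-m\kappa-\delta/4 .
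\]
By Lemma~\ref{l:logit}, $P_i$ is $m\lambda$-Lipschitz, so $\sum_i\E_F[P_i]\ge\Rev(L(G),G)-\delta/4$. Our parameters satisfy $nm\kappa+(n+1)\delta/4\le2nm\theta$ and $2\omega/\theta\le nm\theta$. Payments in bucket $0$ are nonnegative. By \eqref{eq:LG}, the revenue is at least $\beta\,(\OPT(F)-7nm\theta)$. Since $\beta\ge1-3\theta$ and $\OPT(F)\le nm$, this is at least $\OPT(F)-10nm\theta=\OPT(F)-\eps$.
\end{proof}

The induction does not use a common prior. It uses only that each agent best responds to some market within distance $\omega$ of $G$, and that this is common knowledge.

\subsection{Redesign in a changing market}

Consider rounds $\tau=1,2,\dots$. In round $\tau$, a state and a new set of agents are drawn from a market $F^\tau$, independently of the past. The agents play an arbitrary BNE of the auction announced for that round.

The auctioneer starts with any auction of the form $\auc(G)$. In each round $\tau>N$, she takes the states and the vectors $2b_i^0$ from the last $N$ rounds, forms the estimate $G^\tau$ of Lemma~\ref{l:est}(i), and runs $\auc(G^\tau)$. By Theorem~\ref{t:fp}(i), her data are exact samples from the past markets, however poor her earlier estimates were.

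\begin{theorem}\label{t:loop}
Let $N=\lceil8n^2m^2(|\Sigma|+2\ln(1/\zeta))/\omega^2\rceil$, which is polynomial in $n$, $m$, $|\Sigma|$, $1/\eps$ and $\ln(1/\zeta)$. Suppose that the markets have independent items and that $d(F^\tau,F^{\tau+1})\le\omega/(2N)$ for all $\tau$. Then in each round $\tau>N$, with probability at least $1-\zeta$ over the past, every BNE of the auction has revenue at least $\OPT(F^\tau)-\eps$.

For arbitrarily correlated items, the same holds with the estimate of Lemma~\ref{l:est}(ii) and an $N$ that is exponential in $m$.
\end{theorem}
\begin{proof}
The last $N$ markets are within distance $\omega/2$ of $F^\tau$. By Lemma~\ref{l:est}(i), $d(F^\tau,G^\tau)\le\omega$ with probability at least $1-\zeta$. Apply Theorem~\ref{t:fp}(ii). For correlated items, use Lemma~\ref{l:est}(ii) with $H=\lceil4nm/\omega\rceil$, and take $N$ large enough that the terms in $1/\sqrt N$ total at most $\omega/4$.
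\end{proof}

The theorem applies to all the markets of Section~\ref{s:neg}. In those markets first-price auctions learned from their own bids approach the optimal revenue, while truthful auctions learned from any amount of data do not.

\section{Discussion and Conclusions}

\begin{itemize}
\item The revelation principle is discontinuous in the designer's knowledge. If she knows the market exactly, truthfulness costs nothing. If one parameter is uncertain by an arbitrarily small amount, truthfulness can cost almost all of the revenue.

\item Inference is compatible with nearly optimal revenue, even for multi-dimensional agents. One small bucket reveals the types. It is the other buckets that make the auction non-truthful: they let each agent adapt to details of the market that the auctioneer cannot learn exactly.

\item Our positive results concern data and incentives, not computation. Constructing $L(G)$ requires an optimal mechanism for $G$, whose support can be exponentially large, and we have not tried to optimize the polynomials. The agents are short-lived and best respond exactly.

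\item Each agent submits $K+1$ price vectors, and the later buckets are there to rule out bad equilibria. We do not know whether a single price vector per agent suffices.
\end{itemize}

\appendix
\section{Proofs}

\begin{proofof}{Lemma~\ref{l:est}}
For (i), let $\bar F$ be the market with independent items whose marginals are the averages of those of the $N$ markets. For product distributions, $W$ is the sum of the distances between the marginals. So $d(F,\bar F)\le\Delta$ by convexity.

In one dimension, $W$ is the integral of the absolute difference of the distribution functions. At each point the empirical distribution function has variance at most $1/(4N)$, so each marginal contributes at most $1/(2\sqrt N)$ in expectation. Similarly, by the Cauchy--Schwarz inequality, $\E[\TV(G_0,\bar F_0)]\le\frac12\sqrt{|\Sigma|/N}$. Thus $\E[d(G,\bar F)]\le nm\sqrt{|\Sigma|/N}$. Changing one sample changes $d(G,\bar F)$ by at most $2nm/N$, and McDiarmid's inequality gives the bound.

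For (ii), let $\bar F_i$ be the average of agent $i$'s $N$ type distributions. Partition $[0,1]^m$ into $H^m$ cubes of side $1/H$. Then $W(G_i,\bar F_i)$ is at most $m/H$ plus $m$ times the total variation distance between the induced distributions on cubes. That distance has expectation at most $\frac12\sqrt{H^m/N}$. The rest of the argument is unchanged.
\end{proofof}

\begin{proofof}{Theorem~\ref{t:smooth}}
Let $\tilde x(s,\sigma)$ be the allocation of $M$ on reports $s$. Agent $i$'s options are pairs $(s_i,c_i)\in S_i\times\{0,1\}$, consisting of a surrogate type and a decision to accept. He receives $c_i\,\tilde x_i(s,\sigma)$, which is feasible by downward closure. We will choose $\nu_i$ so that, when his report is drawn from $G_i$, his surrogate has distribution $F_i$.

Fix $i$. Let $\tilde z$, $\tilde p$ and $u$ be his interim allocation, payment and utility \eqref{eq:u} under $M$ in $F$. Let $\hat z(s)$ be his interim allocation when the other reports are drawn from $F$ but the state is drawn from $G_0$. With $\eta=\TV(F_0,G_0)$ we have $\|\hat z-\tilde z\|_\infty\le\eta$. Define the forecast $\pi(s,c)=c\,\hat z(s)$ and the bounded weight
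\[
w(t,s,c)=c\,\big(t\cdot\hat z(s)-(1-\theta)\,\tilde p(s)\big).
\]

\emph{Calibration.} Let $g_t>0$ be the masses of $G_i$ on its finite support. For a vector $\phi=(\phi_t)$ define
\[
\alpha_\phi(s)=\tfrac1\lambda\ln\sum_{t,c}g_t\,e^{\lambda(w(t,s,c)-\phi_t)},\qquad
\Phi(\phi)=\sum_tg_t\phi_t+\int\alpha_\phi\,dF_i .
\]
The function $\Phi$ is smooth, and it is unchanged when a constant is added to $\phi$. Let $g=\min_tg_t$. When $\min_t\phi_t=0$, the terms with $c=0$ show that $\Phi(\phi)\ge g\max_t\phi_t+\frac1\lambda\ln g$. So $\Phi$ has a minimizer $\phi$. Write $\alpha=\alpha_\phi$, and let $Q$ be the product of $G_i$, $F_i$ and counting measure on $\{0,1\}$. Define a measure $\Gamma$ on triples $(t,s,c)$ by
\[
d\Gamma=e^{\lambda(w(t,s,c)-\phi_t-\alpha(s))}\,dQ .
\]
Its $s$-marginal is $F_i$, by the definition of $\alpha$. Its $t$-marginal is $G_i$, because $\nabla\Phi(\phi)=0$. Let
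\[
\nu(ds,c)=Z^{-1}e^{-\lambda((1-\theta)c\,\tilde p(s)+\alpha(s))}\,F_i(ds),
\]
where $Z$ normalizes the total mass to one. The options with $c=0$ have positive mass and zero forecast. For $t$ in the support of $G_i$, the measure $\mu_t$ is the conditional distribution of $(s,c)$ given $t$ under $\Gamma$. So under $G$ every agent's surrogate has the same distribution as his type has under $F$, and the mechanism is calibrated to $G$.

\emph{Revenue is nearly the accepted payment.} Let $\bar\mu$ be the $(s,c)$-marginal of $\Gamma$. By Lemma~\ref{l:logit}(i) and the convexity of relative entropy,
\[
\lambda\,\E_{G_i}[P]\ \ge\ \KL(\bar\mu\|\nu)=\E_\Gamma[\ln\bar\mu(c\,|\,s)]+\lambda(1-\theta)\,\E_\Gamma[c\,\tilde p]+\lambda\,\E_{F_i}[\alpha]+\ln Z .
\]
The first term on the right is at least $-\ln2$. The options with $c=0$ and Jensen's inequality give $\ln Z\ge-\lambda\,\E_{F_i}[\alpha]$. Therefore
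\begin{equation}\label{eq:a1}
\E_{G_i}[P]\ \ge\ (1-\theta)\,\E_\Gamma[c\,\tilde p]-(\ln2)/\lambda .
\end{equation}

\emph{The weight of $\Gamma$ is large.} Let $W_i=W(F_i,G_i)$, and partition $[0,1]^m$ into $\lambda^m$ cubes of side $1/\lambda$. Draw $(t,s')$ from an optimal coupling of $G_i$ and $F_i$. Draw $s$ from $F_i$ conditioned on the cube of $s'$, and set $c=1$. The resulting distribution $\Gamma_0$ of $(t,s,c)$ has $t$-marginal $G_i$ and $s$-marginal $F_i$, and $\E_{\Gamma_0}\|t-s\|_1\le W_i+m/\lambda$.

The density $d\Gamma_0/dQ$ is at most the reciprocal of the $F_i$-mass of the cube of $s$. So $\E_{\Gamma_0}[\ln(d\Gamma_0/dQ)]$ is at most the entropy of that cube, which is at most $m\ln\lambda$. Since $\KL(\Gamma_0\|\Gamma)\ge0$, it follows that
\[
\lambda\,\E_{\Gamma_0}[w-\phi-\alpha]\le m\ln\lambda .
\]
Since $Q$ has total mass $2$, we also have $\lambda\,\E_\Gamma[w-\phi-\alpha]=\E_\Gamma[\ln(d\Gamma/dQ)]\ge-\ln2$. The expectation of $\phi+\alpha$ is the same under $\Gamma$ and $\Gamma_0$. Hence
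\begin{equation}\label{eq:a2}
\E_\Gamma[w]\ \ge\ \E_{\Gamma_0}[w]-(m\ln\lambda+\ln2)/\lambda .
\end{equation}

\emph{From weight to payment.} By the definition of $u$ and the truthfulness of $M$,
\[
w(t,s,c)\le u(t)+\theta c\,\tilde p(s)+m\eta,\qquad
w(t,s,1)\ge u(s)+\theta\,\tilde p(s)-\|t-s\|_1-m\eta .
\]
Since $u$ is $1$-Lipschitz, $\E_{G_i}[u]\le\E_{F_i}[u]+W_i$. Substituting these bounds into \eqref{eq:a2} gives
\[
\E_\Gamma[c\,\tilde p]\ \ge\ \E_{F_i}[\tilde p]-\frac1\theta\Big(2W_i+2m\eta+\frac{m+m\ln\lambda+\ln2}{\lambda}\Big).
\]
Combine this with \eqref{eq:a1}. Using $\tilde p\le m$ and $(1+2\ln2+\ln\lambda)/\lambda\le\theta^2$, we obtain
\[
\E_{G_i}[P]\ \ge\ \E_{F_i}[\tilde p]-2m\theta-2(W_i+m\eta)/\theta .
\]
Summing over the agents proves the theorem.
\end{proofof}

\end{document}
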